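# Fluctuations of intermediate level sets of the two-dimensional discrete Gaussian Free Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The level set of the discrete Gaussian Free Field (DGFF) at $\lambda$ times the height of its maximum converges, after normalization, to a Liouville Quantum Gravity (LQG) measure. We determine the fluctuations around this limit, including local structure, for the DGFF in a square of side $N$ and every $\lambda\in(0,1)$. The leading correction is of order $1/\log N$. It starts an expansion to all orders, whose coefficients are derivatives of the LQG measure in its parameter. A contour integral of complex LQG measures sums this expansion, and gives the size of the level set up to its square root times $\sqrt{\log\log N}$. The remaining error obeys a central limit theorem. Its limit is a white noise in space with LQG intensity, and a single oscillating mode in the height. This solves, on the square, a problem of Biskup and Louidor.

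## 1. Introduction

The high points of the two-dimensional DGFF are by now well understood to first order. Normalize the field in an $N\times N$ box to have variance $\log N+O(1)$ in the bulk. Bolthausen, Deuschel and Giacomin [BDG] showed that its maximum is asymptotic to $2\log N$. For $\lambda\in(0,1)$ and $\gamma:=2\lambda$, let $\Gamma_N$ be the set of sites where the field is at least $\gamma\log N$. Daviaud [Da] found that $|\Gamma_N|=N^{2-2\lambda^2+o(1)}$. Biskup and Louidor [BL] then proved that $\Gamma_N$, with its counting measure divided by
$$K_N:=\frac{N^{2-2\lambda^2}}{\sqrt{\log N}},$$
converges in law to a multiple of the LQG measure $Z_\gamma$. Analogous theorems are now known for near-maximal heights [BGL], for random walk local time [AB, Je1] and for other log-correlated fields [JLW].

These results identify a random leading term. Problem 2.7 of [BL] asks for the limit law of the fluctuations around it, and suggests placing all the fields on one probability space. Branching random walks suggest an answer: there, the fluctuations of exponential sums around their limits are Gaussian for $\lambda<1/2$ and stable for $\lambda>1/2$ [IKM1].

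The purpose of this paper is to solve the problem, and the answer for level sets is different. It involves the analytic continuation $Z_z$ of $Z_\gamma$ to complex parameters. With $D$ the unit square, we prove that
$$|\Gamma_N|=\frac1{2\pi i}\int_{\lambda-i\sqrt{2-\lambda^2}}^{\lambda+i\sqrt{2-\lambda^2}}N^{2-\gamma z+z^2/2}\,Z_z(D)\,\frac{dz}z\;+\;\mathcal N_N\sqrt{|\Gamma_N|\log\log N},\tag{1.1}$$
where $\mathcal N_N$ converges to a centered normal variable of explicit variance, independent of the continuum field. The saddle point of the integral at $z=\gamma$ produces the limit of [BL], followed by corrections of every order in $1/\log N$. The last term is Gaussian for all $\lambda\in(0,1)$, so no transition occurs at $\lambda=1/2$.

## 2. Main results

### 2.1 The coupling and the chaos

Let $D:=(0,1)^2$, $D_N:=D\cap N^{-1}\mathbb Z^2$ and $n:=\log N$, with $N\ge16$. Let $h$ be the continuum free field in $D$, that is, the standard Gaussian on $H^1_0(D)$ for $\langle u,v\rangle_\nabla:=\frac1{2\pi}\int\nabla u\cdot\nabla v$. Its covariance is
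$$G(x,y)=-\log|x-y|+U(x,y),$$
with $U$ harmonic in each variable.

Cut each lattice cell along a diagonal. If $u\in H_0^1(D)$ is affine on each resulting triangle, then $\int|\nabla u|^2$ is the sum of the squared increments of $u$ over the lattice edges. The orthogonal projection $h^N$ of $h$ onto these functions is therefore a DGFF in $D_N$; see [Sh]. We use this coupling throughout, and set $h^N:=0$ off $D$.

The covariance $G_N$ of $h^N$ is $\pi/2$ times the Green function of simple random walk, so the field in [BL] is $\sqrt{2/\pi}\,h^N$. With $G_N(x,\cdot)$ extended affinely to the triangles, $h^N(x)=\langle h,G_N(x,\cdot)\rangle_\nabla$. Let $\mathfrak a$ be $\pi/2$ times the potential kernel. By [LL, Theorem 4.4.4],
$$\mathfrak a(w)=\log|w|+c_0+O(|w|^{-2}),\qquad e^{2c_0}=8e^{2\gamma_{\rm Euler}}.\tag{2.1}$$

For $\gamma\in(0,2)$, the LQG measure is
$$Z_\gamma(dx):=\lim_{\epsilon\downarrow0}\,(e^{c_0}\epsilon)^{\gamma^2/2}e^{\gamma\bar h_\epsilon(x)}dx,$$
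where $\bar h_\epsilon$ is the circle average. The limit exists in $L^1$ against continuous, compactly supported functions, and $Z_\gamma(D)\in(0,\infty)$ a.s. [DS, Be].

To record local structure, fix a finite set $\Lambda\subset\mathbb Z^2\setminus\{0\}$ and let
$$\xi(x):=\bigl(h^N(x)-h^N(x+w/N)\bigr)_{w\in\Lambda}.$$
Let $p$ be the centered Gaussian density on $\mathbb R^\Lambda$ with covariance $\Sigma_{ww'}:=\mathfrak a(w)+\mathfrak a(w')-\mathfrak a(w-w')$. For $z\in\mathbb C$, let $\nu_z(d\xi):=p(\xi-z\mathfrak a)\,d\xi$. This is a complex measure of total mass one, and $\nu_\gamma$ is the local law found in [BL].

A *test function* is a measurable $f\colon\overline D\times\mathbb R\times\mathbb R^\Lambda\to\mathbb R$ such that:

- $f(x,u,\xi)$ is $C^2$ in $x$, and is bounded together with these derivatives;
- $f(x,u,\xi)=0$ for all $u$ below some constant.

For $\operatorname{Re}z>0$, set
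$$F_z(x,\xi):=\int f(x,u,\xi)e^{-zu}du,\qquad \hat f_z(x):=\int F_z(x,\xi)\,\nu_z(d\xi).$$
Our object of study is
$$S_N(f):=\sum_{x\in D_N}f\bigl(x,\,h^N(x)-\gamma n,\,\xi(x)\bigr),\qquad\gamma=2\lambda .$$
We allow $\lambda$ to depend on $N$, so the centering sequence is arbitrary. The point measure of [BL] is $S_N/K_N$. The choice $f=1_{\{u\ge0\}}$ gives $S_N(f)=|\Gamma_N|$ and $\hat f_z=1/z$.

Let $\mathcal U$ be the open convex set
$$\mathcal U:=\{\operatorname{Re}z>0,\ |z|<\sqrt2\}\cup\{1\le\operatorname{Re}z<2,\ |\operatorname{Im}z|<2-\operatorname{Re}z\}.$$
The next statement is a version of known facts [LRV, JSW]. We prove it because we need bounds up to $\partial D$.

**Proposition 2.1.** *For each test function $f$ there is a random holomorphic function $z\mapsto Z_z(\hat f_z)$ on $\mathcal U$, determined by $h$, which equals $\int\hat f_\gamma\,dZ_\gamma$ a.s. at each $\gamma\in(0,2)$. The supremum of its modulus over any compact subset of $\mathcal U$ is integrable. For $\operatorname{Re}z\ge\varepsilon>0$ and $|z|<\sqrt2$,*
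$$\|Z_z(\hat f_z)\|_2\le C(f,\varepsilon)\,(2-|z|^2)^{-1/2}.$$

### 2.2 Expansion around the limit

We begin with the corrections in powers of $1/\log N$.

**Theorem 2.2.** *For each test function $f$ and each $m\ge1$, uniformly for $\lambda$ in compact subsets of $(0,1)$,*
$$E\,\Biggl|\frac{S_N(f)}{K_N}-\frac1{\sqrt{2\pi}}\sum_{j=0}^{m-1}\frac{(-1)^j}{j!\,(2\log N)^j}\,\frac{d^{2j}}{dz^{2j}}Z_z(\hat f_z)\Big|_{z=\gamma}\Biggr|=O\bigl((\log N)^{-m}\bigr).$$

The case $m=1$ recovers the limit theorem of [BL] on the square. The case $m=2$ identifies the fluctuations around that limit. For example, fix $\lambda$ and let $f$ depend only on $(x,u)$. Then $\log N$ times the difference between $S_N/K_N$ and its limit converges in $L^1$ to
$$-\frac1{2\sqrt{2\pi}}\,\bigl(Z_\gamma''-2uZ_\gamma'+u^2Z_\gamma\bigr)(dx)\;e^{-\gamma u}du,$$
where primes denote derivatives in $\gamma$.

### 2.3 An explicit formula and its Gaussian error

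We now go beyond all orders of this expansion. Set $\tau_*:=\sqrt{2-\lambda^2}$ and $z_*:=\lambda+i\tau_*$, and define
$$P_N(f):=\frac1{2\pi i}\int_{\bar z_*}^{z_*}N^{2-\gamma z+z^2/2}\,Z_z(\hat f_z)\,dz,\tag{2.2}$$
with the integral along the vertical segment. By Proposition 2.1, it converges absolutely in $L^2$.

**Theorem 2.3.** *For each test function $f$ and each $\varepsilon>0$ there is $C<\infty$ such that, for all $N$ and all $\lambda\in[\varepsilon,1]$,*
$$E\bigl(S_N(f)-P_N(f)\bigr)^2\le C\,K_N\log\log N .$$

Our main theorem shows that this bound is sharp, and gives the law of the error. Write
$$\Delta_N(f):=\frac{S_N(f)-P_N(f)}{\sqrt{K_N\log\log N}},\qquad V_\lambda(f):=\frac{e^{-2c_0}}{\sqrt{2\pi(2-\lambda^2)}}\int_D|\hat f_{z_*}|^2\,dZ_\gamma .$$

**Theorem 2.4.** *Let $\lambda_N\to\lambda\in(0,1)$ and define $\Delta_N$ using $\lambda_N$. For each test function $f$,*
$$\bigl(h,\Delta_N(f)\bigr)\ \xrightarrow{\ \rm law\ }\ \bigl(h,\sqrt{V_\lambda(f)}\,\mathcal N\bigr),$$
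*where $\mathcal N$ is a standard normal independent of $h$. For finitely many sequences $\lambda_N$ with distinct limits, each with its own test function, the convergence is joint and the normals are independent.*

Since $\Delta_N$ is linear, the theorem identifies the whole fluctuation field as
$$\operatorname{Re}\bigl[\,W(dx)\otimes e^{-z_*u}du\otimes\nu_{z_*}(d\xi)\,\bigr].$$
Here $W$ is, given $h$, a complex white noise with intensity proportional to $Z_\gamma$. As a function of the height, the error is a damped sinusoid of frequency $\sqrt{2-\lambda^2}$ with a random amplitude and phase.

**Corollary 2.5.** *For each $\lambda\in(0,1)$, the variable $\mathcal N_N$ in (1.1) converges in law, jointly with $h$, to an independent centered normal of variance*
$$\frac{e^{-2\gamma_{\rm Euler}}}{8}\,\frac{\lambda}{\sqrt{2-\lambda^2}} .$$

The amplitude is itself logarithmically correlated in the height. To state this, let $f^b(x,u,\xi):=e^{\lambda_Nb}f(x,u-b,\xi)$.

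**Theorem 2.6.** *Let $\lambda_N\to\lambda\in(0,1)$. Let $b_N^1,\dots,b_N^m$ be integer multiples of $2\pi/\sqrt{2-\lambda_N^2}$ that are $o(\sqrt{\log N})$ and satisfy*
$$\frac{\log(1+|b^i_N-b^j_N|)}{\log\log N}\longrightarrow\theta_{ij}.$$
*Then $(\Delta_N(f^{b^i_N}))_{i\le m}$ converges in law, jointly with $h$, to a vector which, given $h$, is centered Gaussian with covariance $(1-2\theta_{ij})V_\lambda(f)$.*

### 2.4 Remarks and open problems

(1) *Earlier work.* Fourier inversion of complex martingales goes back to Biggins [Bi] for branching random walks. It was developed into expansions of all orders in [GK, KMS], and Theorem 2.2 is the DGFF counterpart of those results. An expansion in martingale limits that ends in a Gaussian term appears, for branching processes, in [IKM2].

The region $\mathcal U$ comes from [DES, LRV], and derivatives of the chaos are studied in [Je2]. White-noise limits of regularized chaos at a *fixed* complex parameter were obtained in [LRV, La]. We borrow from Lacoin [La] the idea of proving such a limit through quadratic variation. We know of no earlier analogue of Theorems 2.3, 2.4 and 2.6, for a lattice field or for a tree.

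(2) *Absence of stable laws.* In the branching analogy, stable fluctuations belong to parameters with real part above one. The contour (2.2) has real part $\gamma/2<1$ and stays inside the $L^2$ disc $|z|<\sqrt2$. This is also why our proofs need no truncation, even for $\lambda\ge1/\sqrt2$, where [BL] required one.

(3) *Near the maximum.* Theorem 2.3 is uniform up to $\lambda=1$. At height $2\log N-\frac34\log\log N-t$, with $0\le t\le\log N$, it bounds the error in $L^2$ by $Ce^t\sqrt{\log N\log\log N}$. We prove no limit law in this regime. The analysis of [CP] for branching Brownian motion should be relevant.

**Problem.** *Find the analogues of Theorems 2.2 and 2.4 when $\lambda_N\to1$.*

(4) *Test functions that miss the frequency.* If $\hat f_{z_*}\equiv0$, the limit in Theorem 2.4 vanishes. We expect Gaussian fluctuations of order $\sqrt{K_N}$ in that case, but do not prove this.

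(5) *Other domains.* We treat only the square. Some restriction is necessary, since the lattice approximations allowed in [BL] may converge arbitrarily slowly.

### 2.5 Proof strategy

We write $f$ as an inverse Laplace transform along the line $z=\lambda+i\tau$. This turns $S_N(f)$ into an integral like (2.2), taken over all $\tau$, with a lattice chaos in place of $Z_z$.

In $L^2$, the lattice chaos differs from its limit by about $N^{|z|^2/2-1}$. The prefactor in (2.2) has modulus $N^{2-3\lambda^2/2-\tau^2/2}$. Their product is $N^{1-\lambda^2}$ for every $\tau$, which explains the square-root error. Section 4 makes this precise, and shows that all but $O(\sqrt{K_N})$ of the error is a continuous martingale indexed by scale.

The main contribution to that martingale comes from frequencies near $\pm\tau_*$. The scale $e^s/N$ contributes a variance of order $K_N/|s|$ for $1\ll|s|\ll\sqrt{\log N}$, and these contributions add up to $K_N\log\log N$. Section 5 proves a law of large numbers for the quadratic variation. The theorems follow in Section 6.

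## 3. Complex chaos

### 3.1 Decomposition into scales

Fix a radial $k\in C_c^\infty(\mathbb R^2)$ with $k(0)=1$ and non-negative Fourier transform $\hat k$. Choose $\varrho\ge1$ so that $k$ vanishes outside $B(0,\varrho)$. The function
$$\ell(w):=\log|w|+\int_{|w|}^\infty k(r)\,\frac{dr}r$$
is smooth, and equals $\log|w|$ for $|w|\ge\varrho$. Dilating $k$ shifts $\ell(0)$, so we may assume $\ell(0)=-c_0$. Since $(r^2e^{-2\ell(r)})'=2rk(r)e^{-2\ell(r)}$, we have
$$\int_{\mathbb R^2}k(w)e^{-2\ell(w)}dw=\pi.\tag{3.1}$$

Let $(e_m)$ be an orthonormal basis of Dirichlet eigenfunctions of $-\Delta$ in $D$, with eigenvalues $\mu_m^2$. For independent two-sided Brownian motions $W_m$, set
$$h_t:=\sum_me_m\int_{-\infty}^te^{-r}\,\hat k(e^{-r}\mu_m)^{1/2}\,dW_m(r).$$
Let $(\mathcal F_t)$ be the filtration of their increments. Each $h_t$ is smooth. Since $\int e^{-2r}\hat k(e^{-r}\mu)\,dr=2\pi/\mu^2$, we may realize $h$ as $h_\infty$.

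By the method of images, $d\langle h(x),h(y)\rangle_t/dt$ is the signed sum of $k(e^t(x-y'))$ over the reflections $y'$ of $y$. If $\operatorname{dist}(x,\partial D)\ge\varrho e^{-t}$, only $y'=y$ contributes, at time $t$ and at all later times. For such $x$ and all $y\in D$,
$$d\langle h(x),h(y)\rangle_t=k(e^t(x-y))\,dt,\qquad C_t(x,y):=E\,h_t(x)h_t(y)=U(x,y)+t-\ell(e^t(x-y)).\tag{3.2}$$
Consequently, for bounded $\psi$ of compact support in $D$,
$$Z_{z,t}(\psi):=\int\psi(x)\,e^{zh_t(x)-z^2t/2}dx$$
is a continuous martingale for large $t$.

To handle the boundary, fix a Whitney cover of $D$ by discs $B$. Each disc has a dyadic radius $\delta$, and its center is at distance between $10\delta$ and $40\delta$ from $\partial D$. There are at most $C/\delta$ discs of radius $\delta$. Let $(\chi_B)$ be a subordinate partition of unity with $\partial^j\chi_B=O(\delta^{-j})$. For a given disc we write
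$$t_0:=\log(\varrho/\delta),\qquad L:=N\delta,\qquad v:=\log L.$$
Then (3.2) holds on $4B$ for $t\ge t_0$. We call $B$ *large* if $L\ge L_0$, where $L_0$ is a sufficiently large constant. The following estimates are proved in the Appendix.

**Lemma 3.1.** *Uniformly over the discs:*

1. *On $4B\times4B$ we have $U=\log\delta+O(1)$, and $\partial^jU=O(\delta^{-j})$ for each $j\ge1$.*
2. *If $B$ is large and $x,y\in D_N\cap4B$, then $G_N(x,y)=n+c_0-\mathfrak a(N(x-y))+U(x,y)+O(L^{-2})$.*
3. *If $B$ is large, $x\in D_N\cap2B$ and $y\in2B$, then $E\,h^N(x)h_n(y)=C_n(x,y)+O\bigl((1+N|x-y|)^{-2}\bigr)$.*

### 3.2 Moments of martingale increments

One estimate serves both for the construction of $Z_z$ and for the law of large numbers in Section 5.

**Lemma 3.2.** *Let $z_1,z_2$ range over a bounded subset of $\mathbb C$, and write $z_1+z_2=\sigma+i\omega$. Let $|w|\le\varrho$, let $t\ge t_0$, and let $|\psi|\le1$ be supported in $B$. Put*
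$$X:=\int\psi(x)\,e^{z_1h_t(x)+z_2h_t(x+e^{-t}w)}dx.$$
*For $q\in[1,2]$ and $t_0\le j\le j'\le\min\{j+1,t\}$,*
$$\bigl\|E(X|\mathcal F_{j'})-E(X|\mathcal F_j)\bigr\|_q\le C\delta^2\exp\Bigl\{\Bigl(\frac2q-2+\frac{q\sigma^2}2\Bigr)(j-t_0)+\frac{\sigma^2-\omega^2}2(t-j)\Bigr\}.$$

*Proof.* Let $x':=x+e^{-t}w$. By (3.2) and Lemma 3.1(1), every entry of the covariance matrix of $(h_{j'}(x),h_{j'}(x'))$ is $j-t_0+O(1)$. Every entry for the increments from $j'$ to $t$ is $t-j+O(1)$. The conditional expectation of the exponential given $\mathcal F_{j'}$ therefore has $L^q$ norm at most
$$A:=C\exp\{q\sigma^2(j-t_0)/2+(\sigma^2-\omega^2)(t-j)/2\}.$$

Cover $B$ by $O(e^{2(j-t_0)})$ disjoint squares of side $e^{-j}$. Each contributes to the difference a term of $L^q$ norm at most $2Ae^{-2j}$, which is centered given $\mathcal F_j$. The field $h_{j'}-h_j$ has range of dependence $\varrho e^{-j}$. So the squares split into boundedly many classes, within which these terms are conditionally independent.

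For independent centered real variables, $E|\sum X_i|^q\le2\sum E|X_i|^q$ [vBE]. Apply this conditionally to the real and imaginary parts in each class. The result is the bound $CAe^{-2j}e^{2(j-t_0)/q}$, as claimed. ∎

*Proof of Proposition 2.1.* For $z=\sigma+i\tau$, let
$$\kappa_q(z):=2-\frac2q-\frac{(q-1)\sigma^2}2-\frac{\tau^2}2 .$$
Then $\kappa_2(z)=1-|z|^2/2$. For $1\le\sigma<2$ we have $\kappa_{2/\sigma}(z)=\frac12((2-\sigma)^2-\tau^2)$. Hence each point of $\mathcal U$ has a neighborhood on which $\kappa_q$ is bounded below by a positive constant, for some $q\in(1,2]$.

Let $\psi:=\chi_B\hat f_z$. Since $h_{t_0}$ has bounded variance on $B$, we have $\|Z_{z,t_0}(\psi)\|_q\le C\delta^{2+\operatorname{Re}z^2/2}$. Lemma 3.2 with $z_2=0$ gives, for integers $j\ge0$,
$$\|Z_{z,t_0+j+1}(\psi)-Z_{z,t_0+j}(\psi)\|_q\le C\delta^{2+\operatorname{Re}z^2/2}e^{-j\kappa_q(z)}.$$
There are $O(1/\delta)$ discs of radius $\delta$, and $\operatorname{Re}z^2>-2$ on $\mathcal U$. So these bounds are summable over $j$ and $B$, locally uniformly in $z$.

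All the terms are holomorphic in $z$. By Cauchy's formula, their sum converges locally uniformly on $\mathcal U$, a.s. and in $L^1$. We call it $Z_z(\hat f_z)$. For $|z|<\sqrt2$, orthogonality of the increments gives
$$\|Z_z(\chi_B\hat f_z)\|_2\le C\delta^{2+\operatorname{Re}z^2/2}(2-|z|^2)^{-1/2}.\tag{3.3}$$
Here $\operatorname{Re}z^2/2\ge\sigma^2-1$, so summing over $B$ gives the stated $L^2$ bound.

Finally, let $\gamma$ be real. The conditional expectations, given $\mathcal F_t$, of the circle-average approximations of $\int\psi\,dZ_\gamma$ converge to $Z_{\gamma,t}(\psi)$. Hence $Z_{\gamma,t}(\psi)=E(\int\psi\,dZ_\gamma\,|\,\mathcal F_t)$, which identifies the limit. By analytic continuation, the whole function is determined by $h$. ∎

## 4. Second moment calculations

Throughout this section $\lambda\in[\varepsilon,1]$, and we write
$$z=\lambda+i\tau,\qquad z'=\lambda+i\tau',\qquad\omega=\tau-\tau',\qquad\beta=z+\bar z'=\gamma+i\omega.$$
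Constants depend only on $\varepsilon$, on $\Lambda$, and on upper bounds for
$$\sup e^{-\lambda u}|f|,\qquad\sup_{x,\xi}\int f^2e^{-\gamma u}du,\qquad\sup_{\tau,\xi}\|F_z(\cdot,\xi)\|_{C^2}.$$
These three quantities do not change when $f$ is replaced by $f^b$.

Until Section 4.4 we fix a large disc $B$ and replace $f$ by $\chi_Bf$. The natural unit of variance is then
$$K_B:=\frac{L^2}{\sqrt v}\,e^{\gamma^2v/2-\gamma^2n}=K_N\,\delta^{2+2\lambda^2}\sqrt{n/v}.$$
Define
$$f^{\rm lo}(x,u,\xi):=\frac1{2\pi}\int_{|\tau|\le2}F_z(x,\xi)e^{zu}d\tau,\qquad\widetilde P_N:=\frac1{2\pi}\int_{|\tau|\le2}N^{2-\gamma z+z^2/2}Z_{z,n}(\hat f_z)\,d\tau .$$
With $f^{\rm hi}:=f-f^{\rm lo}$ and $Y:=\widetilde P_N-P_N(f)$, we have
$$S_N(f)-P_N(f)=S_N(f^{\rm hi})+\bigl[S_N(f^{\rm lo})-\widetilde P_N\bigr]+Y.\tag{4.1}$$

We bound the three terms in turn. Each bound rests on the identity
$$\Bigl|\exp\Bigl\{\frac{z^2+\bar z'^2}2s+\frac{\beta^2}2(v-s)\Bigr\}\Bigr|=e^{\gamma^2v/2}\,\Theta_s,\qquad\Theta_s:=\exp\Bigl\{-\lambda^2s-\frac{\omega^2}2(v-s)-\frac{\tau^2+\tau'^2}2s\Bigr\}.\tag{4.2}$$
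When $X,X'$ are centered Gaussians with variance $v$ and covariance $v-s$, the left side is $|Ee^{zX+\bar z'X'}|$.

For $x,y\in2B$, put $d:=1+N|x-y|$ and $s(x,y):=\min\{\log d,v-1\}$. There are $O(L^2e^{2j})$ lattice pairs with $s(x,y)\in[j,j+1)$. For $x,y\in D_N\cap B$, Lemma 3.1 and (2.1) give
$$\begin{aligned}E\,\xi_w(x)\xi_{w'}(x)&=\Sigma_{ww'}+O(L^{-2}),&E\,\xi_w(x)h^N(x)&=\mathfrak a(w)+O(L^{-1}),\\E\,\xi_w(x)\xi_{w'}(y)&=O(d^{-2}),&E\,\xi_w(x)h^N(y)&=O(d^{-1}).\end{aligned}\tag{4.3}$$

**Lemma 4.1.** *Let $x,y\in D_N\cap B$ and $s=s(x,y)$. There is a $\sigma$-algebra $\mathcal G$, with respect to which $\xi(x)$ and $\xi(y)$ are measurable, with the following properties. Given $\mathcal G$, the pair $(h^N(x),h^N(y))$ is Gaussian with variances $v+O(1)$ and covariance $v-s+O(1)$. Its conditional means $m_1,m_2$ are centered Gaussians of bounded variance. In particular, for some constant $C_1$,*
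$$\bigl|E\bigl(e^{zh^N(x)+\bar z'h^N(y)}\,\big|\,\mathcal G\bigr)\bigr|\le Ce^{\lambda(m_1+m_2)}e^{C_1(\tau^2+\tau'^2)}e^{\gamma^2v/2}\,\Theta_s.\tag{4.4}$$

*Proof.* By Lemma 3.1, the unconditional covariance matrix has the stated form. If $d$ exceeds a large constant $d_0$, condition on $(\xi(x),\xi(y))$. Otherwise condition on $\xi(x)$, with $\Lambda$ enlarged to a fixed set so that this vector determines the original $\xi(y)$.

Choose first $d_0$ and then $L_0$ large. By (4.3), the conditioning vector then has a uniformly invertible covariance matrix, and bounded covariances with the two heights. Gaussian regression proves the first claims, and (4.2) gives (4.4). ∎

### 4.1 High frequencies

**Lemma 4.2.** $E\,S_N(f^{\rm hi})^2\le CK_B$.

*Proof.* As a function of $u$, the product $e^{-\lambda u}f^{\rm hi}$ has Fourier transform $F_z1_{\{|\tau|>2\}}$. Its $L^2$ norm is bounded uniformly in $(x,\xi)$.

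Consider first a single site, and apply Lemma 4.1 with $y=x$. The conditional density of $h^N(x)-\gamma n$ at $u$ is at most
$$Cv^{-1/2}e^{\gamma m_1+\gamma^2v/2-\gamma^2n}e^{-\gamma u}.$$
So each summand of $S_N(f^{\rm hi})$ has second moment $O(K_B/L^2)$. By Cauchy–Schwarz, the pairs with $s<2C_1+1$ contribute $O(K_B)$.

For the other pairs, Parseval's identity writes the conditional expectation of the product of the two summands as
$$\frac1{4\pi^2}\iint_{|\tau|,|\tau'|>2}F_z(x,\xi(x))\,F_{\bar z'}(y,\xi(y))\,e^{-\beta\gamma n}\,E\bigl(e^{zh^N(x)+\bar z'h^N(y)}\,\big|\,\mathcal G\bigr)\,d\tau\,d\tau'.$$
On this range, $e^{C_1(\tau^2+\tau'^2)}\Theta_s\le Ce^{-4s}e^{-\omega^2(v-s)/2}$. By (4.4) and Young's convolution inequality, the pair contributes at most
$$Ce^{\gamma^2v/2-\gamma^2n}e^{-4s}(v-s)^{-1/2}.$$
Summing over the pairs gives $O(K_B)$. ∎

### 4.2 From the lattice to the continuum

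**Lemma 4.3.** $E\bigl(S_N(f^{\rm lo})-\widetilde P_N\bigr)^2\le CK_B$.

*Proof.* The difference equals $\frac1{2\pi}\int_{|\tau|\le2}e^{-z\gamma n}(T^1_z+T^2_z)\,d\tau$, where
$$T_z^1:=\sum_xe^{zh^N(x)}\bigl[F_z(x,\xi(x))-\hat f_z(x)\bigr],\qquad T_z^2:=\sum_x\hat f_z(x)e^{zh^N(x)}-N^2\int\hat f_z\,e^{zh_n}dx.$$
We claim that, for $i=1,2$ and $|\tau|,|\tau'|\le2$,
$$\bigl|E\,T^i_z\overline{T^i_{z'}}\bigr|\le CL^2e^{\gamma^2v/2}\sum_{j=0}^{\lfloor v\rfloor}\Theta_j.\tag{4.5}$$
This suffices. Indeed, the integral of $\Theta_j$ over $[-2,2]^2$ is at most $Ce^{-\lambda^2j}(1+v-j)^{-1/2}$, and these bounds sum to $O(v^{-1/2})$.

By the count of pairs, (4.5) follows once each pair $(x,y)$ is shown to contribute
$$O\bigl(d^{-2}e^{\gamma^2v/2}\,\Theta_{s(x,y)}\bigr).\tag{4.6}$$

*The term $T^1$.* For $d\le d_0$, the bound (4.6) follows from (4.4). Let $d>d_0$, and put $X:=zh^N(x)+\bar z'h^N(y)$. Let $\tilde p$ be the density of $\zeta:=(\xi(x),\xi(y))$. For bounded $\Phi$, the Gaussian shift formula reads
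$$E\,e^X\Phi(\zeta)=Ee^X\int\Phi(\zeta')\,\tilde p(\zeta'-m)\,d\zeta',\qquad m:=E\,\zeta X .$$
The integral is a smooth function of $m$ and of the covariance matrix of $\zeta$. By (4.3),
$$m=(z\mathfrak a,\bar z'\mathfrak a)+O(d^{-1}),\qquad \operatorname{Cov}\zeta=\operatorname{diag}(\Sigma,\Sigma)+O(d^{-2}).$$

Take for $\Phi$ the product of the two brackets in $T^1_z\overline{T^1_{z'}}$. Up to an error $O(d^{-2})$, the integral splits into two factors. By the definition of $\hat f$, both factors vanish when $m=(z\mathfrak a,\bar z'\mathfrak a)$. Each is therefore $O(d^{-1})$. Since $|Ee^X|\le Ce^{\gamma^2v/2}\Theta_s$, we get (4.6).

*The term $T^2$.* Expand $E\,T^2_z\overline{T^2_{z'}}$ into four terms, with signs $+,-,-,+$. In each term, each of $x,y$ is either summed over $D_N$ or integrated against $N^2$ times Lebesgue measure.

By Lemma 3.1, (2.1) and (3.2), all the variances and covariances involved agree with those of $h_n$ up to $O(d^{-2})$. Up to an error (4.6), every integrand therefore equals
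$$\Psi(x,y):=\hat f_z(x)\hat f_{\bar z'}(y)\exp\Bigl\{\frac{z^2}2C_n(x,x)+\frac{\bar z'^2}2C_n(y,y)+z\bar z'C_n(x,y)\Bigr\}.$$
Derivatives of order $j\le2$ of $\Psi$ are $O((N/d)^je^{\gamma^2v/2}\Theta_s)$. By the midpoint rule, replacing a sum by an integral again costs (4.6) per pair of cells. After these replacements the four terms are identical, and they cancel. ∎

### 4.3 The martingale

Let $Y_t:=E(Y|\mathcal F_t)$ for $t\ge t_0$. From now on $s:=n-t$. Define
$$I_s:=\{\tau_*<|\tau|\le2\}\ \text{ for }s>0,\qquad I_s:=\{|\tau|<\tau_*\}\ \text{ for }s<0.$$
Before time $n$, the frequencies $|\tau|<\tau_*$ cancel between $\widetilde P_N$ and $P_N$. After time $n$, only $P_N$ evolves. Thus $Y_t$ is a real continuous martingale with
$$dY_t=\frac{\operatorname{sgn}s}{2\pi}\int_{I_s}N^{2-\gamma z+z^2/2}\,dZ_{z,t}(\hat f_z)\,d\tau .$$
By Itô's formula and (3.2), $Q_t:=d\langle Y\rangle_t/dt$ is given by
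$$Q_t=\frac{N^2e^{2s}}{4\pi^2}\iint_{I_s\times I_s}z\bar z'\,e^{-\beta\gamma n+(z^2+\bar z'^2)s/2}\int k(w)X_t(w)\,dw\;d\tau\,d\tau',\tag{4.7}$$
where
$$X_t(w):=\int\hat f_z(x)\hat f_{\bar z'}(x+e^{-t}w)\,e^{zh_t(x)+\bar z'h_t(x+e^{-t}w)}dx.$$

**Lemma 4.4.** *We have $EY_{t_0}^2\le CK_Bv^{-3/2}$ and, for $t\ge t_0$,*
$$EQ_t\le CK_B\min\Bigl\{\frac1{1+|s|},\ \frac{\sqrt v}{(1+|s|)^2}\Bigr\}.\tag{4.8}$$
*In particular, $EY^2\le CK_B\log v$.*

*Proof.* By (3.2), $|EX_t(w)|\le C\delta^2|e^{\beta^2(v-s)/2}|$. Hence, by (4.2),
$$EQ_t\le CK_B\sqrt v\iint_{I_s\times I_s}e^{2s}\Theta_s\,d\tau\,d\tau'.$$
Since $2-\lambda^2=\tau_*^2$,
$$e^{2s}\Theta_s=\exp\Bigl\{-\frac{\omega^2}2(v-s)-\frac s2(\tau^2-\tau_*^2)-\frac s2(\tau'^2-\tau_*^2)\Bigr\}.$$
Here $v-s\ge0$. As $\tau_*\ge1$, we also have
$$s(\tau^2-\tau_*^2)\ge|s|\,\bigl||\tau|-\tau_*\bigr|\qquad\text{for }\tau\in I_s.\tag{4.9}$$

Using (4.9) in both variables bounds the double integral by $C(1+|s|)^{-2}$. Using it in $\tau$, and the Gaussian factor in $\tau'$, bounds it by $C(1+|s|)^{-1}(1+v-s)^{-1/2}$. These two bounds give (4.8).

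For the initial value, use $Y_{t_0}=\frac1{2\pi}\int_{\tau_*<|\tau|\le2}N^{2-\gamma z+z^2/2}Z_{z,t_0}(\hat f_z)\,d\tau$. As $h_{t_0}$ has bounded variance on $B$, the same computation applies with $s=v+O(1)$. The last claim follows by integrating (4.8). ∎

### 4.4 Summation up to the boundary

We return to a general test function $f$.

**Proposition 4.5.** *For every disc $B$ of the cover,*
$$\|\Delta_N(\chi_Bf)\|_2\le C\delta^{1+\lambda^2}\log^{1/4}(1/\delta).$$

*Proof.* For large discs this follows from (4.1) and Lemmas 4.2–4.4, because $n/v\le C\log(1/\delta)$ and $\log v\le\log n$.

Suppose that $L<L_0$. Then $B$ contains boundedly many lattice sites, and none unless $L\ge1/41$. At these sites $h^N$ has bounded variance, by (A.1) below. Since $|f|\le Ce^{\lambda u}$, we get
$$\|S_N(\chi_Bf)\|_2\le Ce^{-\lambda\gamma n}L^{1+\lambda^2}.$$
The same bound holds for $P_N(\chi_Bf)$, by (3.3), since $2+\operatorname{Re}z^2/2\ge1+\lambda^2$ on the contour. The square of this bound is $CK_N\sqrt n\,\delta^{2+2\lambda^2}$, and here $n\le C\log(1/\delta)$. ∎

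## 5. Convergence of the quadratic variation

In this section $\lambda_N\to\lambda\in(0,1)$. We suppress the index $N$; in limiting expressions, $\lambda,\gamma,\tau_*$ denote the limiting values.

We assume that $f$ has compact support in $x\in D$. Its support then meets finitely many discs, all of them large for large $N$. We take $t_0$ to be the largest of their initial times. Summing over these discs, Section 4 gives
$$S_N(f)-P_N(f)=Y+O_{L^2}(\sqrt{K_N}).\tag{5.1}$$
Formula (4.7) remains valid. So does (4.8), with $K_N$ and $n$ in place of $K_B$ and $v$, because $Q_t^{1/2}$ is a seminorm in $f$. In particular, $EY_T^2=o(K_N)$ for each fixed $T$.

Define the window
$$\mathcal W:=\{t:\ \log n\le|s|\le\sqrt n/\log n\}.$$
By (4.8),
$$\int_{t\notin\mathcal W}EQ_t\,dt=O(K_N\log\log n)=o(K_N\log n).\tag{5.2}$$
By the Kunita–Watanabe inequality, times outside $\mathcal W$ are negligible for cross-variations as well.

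**Proposition 5.1.** *Let $b,b'=o(\sqrt n)$ be integer multiples of $2\pi/\tau_*$ with $\log(1+|b-b'|)/\log n\to\theta$. Let $Y,Y'$ be the martingales associated with $f^b$ and $f^{b'}$. Then*
$$\frac{\langle Y,Y'\rangle_\infty}{K_N\log n}\longrightarrow(1-2\theta)V_\lambda(f)\quad\text{in probability.}$$

*Proof.* Shifting by $b$ multiplies $\hat f_z$ by $e^{-i\tau b}$. The rate $Q_t$ of the cross-variation is therefore (4.7) with the extra factor $e^{-i\tau(b-b')-i\omega b'}$. Fix $T\ge t_0$. We first compare $Q_t$ with $E(Q_t|\mathcal F_T)$, and then compute the latter.

*Step 1: concentration.* Choose $q\in(1,2]$ and $\kappa>0$ such that
$$\kappa_q(\gamma)=(q-1)\Bigl(\frac2q-\frac{\gamma^2}2\Bigr)\ge\kappa$$
for all large $N$. This is possible because the limit of $\gamma$ is less than $2$. Apply Lemma 3.2 in each disc, and sum over the unit time intervals between $T$ and $t$. This gives
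$$\|X_t(w)-E(X_t(w)|\mathcal F_T)\|_1\le Ce^{\gamma^2t/2}\sum_je^{-\kappa j-\omega^2(t-j)/2}\le Ce^{\gamma^2t/2}\bigl(e^{-\kappa T-\omega^2t/4}+e^{-\kappa t/2}\bigr),$$
with $C$ independent of $T$. The last inequality comes from splitting the sum at $j=t/2$.

The modulus of the prefactor in (4.7), multiplied by $e^{\gamma^2t/2}$, is at most
$$CK_N\sqrt n\,\exp\{-s(\tau^2+\tau'^2-2\tau_*^2)/2\}.$$
Using (4.9), we obtain for $t\in\mathcal W$ that
$$\|Q_t-E(Q_t|\mathcal F_T)\|_1\le CK_N\bigl(e^{-\kappa T}/|s|+\sqrt n\,e^{-\kappa t/2}\bigr).$$
Hence
$$\limsup_{N\to\infty}\frac1{K_N\log n}\int_{\mathcal W}\|Q_t-E(Q_t|\mathcal F_T)\|_1\,dt\le Ce^{-\kappa T}.\tag{5.3}$$

*Step 2: the conditional mean.* The values of $h_t-h_T$ at $x$ and at $x+e^{-t}w$ have variance $t-T$. Their covariance is $t-T-\ell(w)+\ell(e^{T-t}w)$. Since $h_T$ is smooth and $\ell(0)=-c_0$,
$$E(X_t(w)|\mathcal F_T)=e^{\beta^2t/2}e^{-z\bar z'(\ell(w)+c_0)}\bigl[Z_{\beta,T}(\hat f_z\hat f_{\bar z'})+o(1)\bigr].$$
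The error tends to zero a.s., uniformly in $\tau,\tau',w$ and $t\in\mathcal W$.

Insert this in (4.7), and use $z\bar z'=\lambda^2+\tau\tau'+i\lambda\omega$. We get
$$E(Q_t|\mathcal F_T)=\frac{K_N\sqrt n}{4\pi^2}\iint_{I_s\times I_s}e^{-\omega^2n/2+(\tau_*^2-\tau\tau'-i\lambda\omega)s}\,e^{-i\tau(b-b')-i\omega b'}\,[H(\tau,\tau')+o(1)]\,d\tau\,d\tau',$$
where
$$H(\tau,\tau'):=z\bar z'\,Z_{\beta,T}(\hat f_z\hat f_{\bar z'})\int k(w)e^{-z\bar z'(\ell(w)+c_0)}dw .$$
The function $H$ is continuous in $(\lambda,\tau,\tau')$. By $|z_*|^2=2$ and (3.1),
$$H(\tau_*,\tau_*)=2\pi e^{-2c_0}Z_{\gamma,T}(|\hat f_{z_*}|^2).$$

The parts $\tau>0$ and $\tau<0$ of the integral are complex conjugates. In the first, substitute $\tau=\tau_*+y/s$ and $\omega=y'/\sqrt n$. For either sign of $s$, we have $y>0$. The modulus of the first exponential is
$$\exp\{-\omega^2t/2-s(\tau^2+\tau'^2-2\tau_*^2)/2\}\le e^{-y'^2/4-y/2},$$
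by (4.9).

On $\mathcal W$ we have $|s|\to\infty$ and $s/\sqrt n\to0$. So the range of $(y,y')$ tends to $(0,\infty)\times\mathbb R$, and the first exponential tends to $e^{-y'^2/2-2\tau_*y}$. By the assumptions on $b$ and $b'$, the second exponential equals $e^{-iy(b-b')/s}+o(1)$. Dominated convergence gives, uniformly on $\mathcal W$,
$$E(Q_t|\mathcal F_T)=\frac{K_N}{|s|}\Biggl[\frac{V_T}{1+(b-b')^2/(2\tau_*s)^2}+o(1)\Biggr],\qquad V_T:=\frac{e^{-2c_0}}{\sqrt{2\pi}\,\tau_*}Z_{\gamma,T}(|\hat f_{z_*}|^2).$$

Integrating over both signs of $s$ yields $K_N\log n\,[(1-2\theta)V_T+o(1)]$. Since $V_T\to V_\lambda(f)$ in $L^1$ as $T\to\infty$, the claim follows from (5.2) and (5.3). ∎

Distinct levels do not interact.

**Lemma 5.2.** *Let $Y,Y'$ be the martingales for two compactly supported test functions, at levels $\lambda_N,\lambda'_N$ with distinct limits in $(0,1)$. Let $K_N,K_N'$ be their normalizations. Then $\langle Y,Y'\rangle_\infty/(\sqrt{K_NK_N'}\log n)\to0$ in probability.*

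*Proof.* The rate of the cross-variation has the form (4.7), now with $\operatorname{Re}z'=\lambda'$ and with $e^{-\beta\gamma n}$ replaced by $e^{-2(\lambda z+\lambda'\bar z')n}$. Take absolute values inside all the integrals. The expected modulus of the rate is then at most
$$Ce^{C|s|}N^{2-2\lambda^2-2\lambda'^2+(\lambda+\lambda')^2/2}=Ce^{C|s|}\sqrt{nK_NK'_N}\;N^{-(\lambda-\lambda')^2/2}.$$
This is negligible on $\mathcal W$, where $|s|\le\sqrt n$. The other times are covered by (5.2). ∎

We also need a standard form of the martingale central limit theorem.

**Lemma 5.3.** *Let $M^N$ be continuous, $L^2$-bounded martingales for $(\mathcal F_t)_{t\ge t_0}$. Suppose that $E(M_T^N)^2\to0$ for each $T$, and that $\langle M^N\rangle_\infty\to V<\infty$ in probability. Then, for every bounded $\mathcal F_\infty$-measurable $\Xi$,*
$$E\,\Xi e^{iM^N_\infty}\to E\,\Xi e^{-V/2}.$$

*Proof.* By stopping when the quadratic variation reaches a large constant, we may assume that it is bounded. Then $\mathcal M_t:=\exp(iM_t^N+\langle M^N\rangle_t/2)$ is a martingale, bounded uniformly in $N$. For each $T$, we have $\mathcal M_T\to1$ in $L^1$.

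Hence $E\,\Xi'\mathcal M_\infty\to E\,\Xi'$ for bounded $\mathcal F_T$-measurable $\Xi'$. By approximation in $L^1$, this extends to all bounded $\mathcal F_\infty$-measurable $\Xi'$. Take $\Xi':=\Xi e^{-V/2}$. ∎

## 6. Proofs of main theorems

*Proof of Theorem 2.3.* There are $O(1/\delta)$ discs of radius $\delta$. By Proposition 4.5 and Minkowski's inequality,
$$\|\Delta_N(f)\|_2\le C\sum_{\delta\text{ dyadic}}\delta^{\lambda^2}\log^{1/4}(1/\delta)\le C'.\qquad∎$$

*Proof of Theorem 2.2.* By Theorem 2.3, $(S_N(f)-P_N(f))/K_N$ is polynomially small in $N$. It remains to expand
$$\frac{P_N(f)}{K_N}=\frac{\sqrt n}{2\pi i}\int_{\bar z_*}^{z_*}e^{n(z-\gamma)^2/2}Z_z(\hat f_z)\,dz.$$
On the parts of the contour with $|\operatorname{Im}z|\ge1$ we have $\operatorname{Re}(z-\gamma)^2\le\lambda^2-1<0$. By Proposition 2.1, these parts are polynomially small in $L^1$.

Fix a small $\eta>0$. Deform the rest of the contour to the polygon with vertices
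$$\lambda-i,\qquad\gamma-i\eta,\qquad\gamma+i\eta,\qquad\lambda+i.$$
By convexity, the polygon lies in a fixed compact subset of $\mathcal U$. On its two slanted sides, $|\operatorname{Re}z-\gamma|\le\lambda|\operatorname{Im}z|$ and $|\operatorname{Im}z|\ge\eta$. Thus $\operatorname{Re}(z-\gamma)^2\le-(1-\lambda^2)\eta^2$ there, and these sides are polynomially small too. We are left with
$$\frac{\sqrt n}{2\pi}\int_{-\eta}^\eta e^{-n\omega^2/2}Z_{\gamma+i\omega}(\hat f_{\gamma+i\omega})\,d\omega .$$

Expand the holomorphic function around $\omega=0$. By Cauchy's estimates and Proposition 2.1, the remainder after degree $2m-1$ is $O(\omega^{2m})$ in $L^1$. The odd terms integrate to zero. For the even terms,
$$\sqrt{\frac n{2\pi}}\int_{\mathbb R}e^{-n\omega^2/2}\,\frac{(i\omega)^{2j}}{(2j)!}\,d\omega=\frac{(-1)^j}{j!\,(2n)^j}.$$
This proves the theorem. ∎

*Proof of Theorems 2.4 and 2.6.* By Proposition 4.5, the discs of radius below $\delta_0$ contribute $O(\delta_0^{\lambda^2/2})$ to $\Delta_N(f)$ in $L^2$. This is uniform in $N$ and in the shifts $b$. Their effect on $V_\lambda(f)$ vanishes as $\delta_0\downarrow0$. We may thus assume that all test functions have compact support in $x$.

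By (5.1), each $\Delta_N$ can then be replaced by $Y/\sqrt{K_N\log n}$. Take any linear combination of these normalized martingales. At each fixed time it tends to zero in $L^2$. Its quadratic variation converges by Proposition 5.1 and Lemma 5.2; for Theorem 2.4 we take $b=b'=0$ in the former. Lemma 5.3 and the Cramér–Wold device give the asserted convergence, jointly with $h$. ∎

*Proof of Corollary 2.5.* For $f=1_{\{u\ge0\}}$ we have $|\hat f_{z_*}|^2=1/2$, so
$$V_\lambda(f)=\frac{e^{-2c_0}Z_\gamma(D)}{2\sqrt{2\pi}\,\tau_*}.$$
By Theorem 2.2, $|\Gamma_N|/K_N\to Z_\gamma(D)/(\gamma\sqrt{2\pi})>0$ in probability. The ratio of these two quantities is the constant $e^{-2c_0}\lambda/\tau_*$. The claim follows from Theorem 2.4 and (2.1). ∎

## Appendix

Here we prove the Green function estimates used above. For $x\in D$, let $x^*$ be its reflection in the nearest side of the square. Comparison with the corresponding half-plane gives
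$$U(x,y)\le\log|x^*-y|,\qquad G_N(x,y)\le\mathfrak a(N(x^*-y))-\mathfrak a(N(x-y)),\tag{A.1}$$
the second inequality for $x,y\in D_N$.

*Proof of Lemma 3.1.* (1) The function $U(x,\cdot)$ is the harmonic extension of $\log|x-\cdot|$ from $\partial D$. Hence $U(x,y)\ge\log\operatorname{dist}(x,\partial D)$. With (A.1), this gives $U=\log\delta+O(1)$ on $8B\times8B$. Interior estimates for harm
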